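\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,esint}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\real}{{\rm Re\,}}
\newcommand{\supp}{{\rm supp\,}}
\newcommand{\Cauchy}{{\mathbf C}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\G}{{\mathcal G}_{\C}}
\newcommand{\norm}[1]{{\left\|{#1}\right\|}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Uniqueness and stability for planar admittivities\\ below the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a bounded complex-valued conductivity in a planar Lipschitz domain is determined by its Dirichlet-to-Neumann map on an arbitrarily small boundary arc, provided that it is piecewise in $H^s$ for some $s>s_0$, where $s_0<1$ is an absolute constant. This is less than the scale-invariant regularity $H^1$, and it covers $W^{1,p}$ for a range of exponents $p<2$. Bounded families of such conductivities have stable recovery in the $L^2$ norm. The proof combines a Carleman estimate whose weight depends on the coefficient with a rigidity theorem for local correspondences between two equations.
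\end{abstract}

\section{Introduction}

Let $\Omega\subset\C$ be a bounded Lipschitz domain and let $K\geq1$. When a body is probed with alternating currents its conductivity is a complex number, called admittivity. We write $\gamma\in\G(K,\Omega)$ when $\gamma:\Omega\to\C$ is measurable and takes values in the convex set
\begin{equation}\label{eqValues}
\{c\in\C:\ \real c\geq K^{-1},\ |c|\leq K\}.
\end{equation}
Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. For $f,g\in H^{1/2}(\partial\Omega)$ supported in $\Gamma$, the local Dirichlet-to-Neumann (DtN) map is given by
$$\langle\Lambda_\gamma^\Gamma f,g\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v,$$
where $u,v\in H^1(\Omega)$ have traces $f,g$ and $\nabla\cdot(\gamma\nabla u)=0$. Calder\'on's problem \cite{Calderon} asks whether this map determines $\gamma$, and whether it does so continuously.

For real coefficients and $\Gamma=\partial\Omega$ both questions are well understood. Following \cite{Nachman,BrownUhlmann}, Astala and P\"aiv\"arinta \cite{AP} obtained uniqueness with no regularity at all. Following \cite{BFR,CFR}, Faraco and Prats \cite{FP} showed that a common integral modulus of continuity is the right condition for stability, as conjectured in \cite{AlessandriniOpen}. For local measurements see \cite{IUY,PlanarLocal}. The treatment of rough coefficients in \cite{AP,BFR,CFR,FP} rests on the fact that a real solution is the real part of a quasiregular mapping. This is lost when $\gamma$ is complex.

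Accordingly, much less is known for admittivities. Francini \cite{Francini} dealt with twice differentiable coefficients with small imaginary part, and Bukhgeim's method \cite{Bukhgeim} removed the smallness. Uniqueness for Schr\"odinger potentials in $L^p$, $p>1$, was reached in \cite{CarsteaWang,Feizmohammadi}; this corresponds to $\gamma\in W^{2,p}$. Once differentiable admittivities are treated in \cite{LTV}, and piecewise constant ones in \cite{BerettaFrancini}. Apart from the latter case, the equation is handled as a perturbation of a constant coefficient one. The natural limit for this approach is $\nabla\gamma\in L^2$, the scale-invariant condition. Beyond it the perturbation may grow under blow-up, and for general drifts in $L^p$, $p<2$, even unique continuation fails \cite{Mandache}.

In this paper we go past that limit, using measurements on one arc only.

\begin{definition}
An \emph{admissible partition} of $\Omega$ is a finite family of disjoint Lipschitz subdomains $\Omega_i$ which covers $\Omega$ up to a null set and has the following property. Each $\Omega_i$ is the last term of a chain of subdomains of the family in which the first one shares an open boundary arc with $\Gamma$, and consecutive ones share an open boundary arc.
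\end{definition}

The trivial partition $\{\Omega\}$ is admissible, and our result is new already in that case, to the best of our knowledge even for $\Gamma=\partial\Omega$.

\begin{theorem}\label{theoMain}
There exists an absolute constant $s_0<1$ with the following property. Let $s>s_0$, let $\{\Omega_i\}$ be an admissible partition and let $\gamma_1,\gamma_2\in\G(K,\Omega)$ belong to $H^s(\Omega_i)$ for every $i$. If $\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$, then $\gamma_1=\gamma_2$ almost everywhere.
\end{theorem}

There is no smallness assumption on the imaginary parts. Since $W^{1,p}\cap L^\infty\subset H^s$ for $s<p/2$ and $p\leq 2$, the theorem applies to $W^{1,p}$ whenever $p>2s_0$. It allows oscillation of unit size at all scales around sets of positive dimension. An example is $\gamma(z)=2+i\sin(\log{\rm dist}(z,E))$, with $E$ a self-similar Cantor set of small dimension.

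We obtain the following counterpart of the stability theorem of \cite{FP}.

\begin{corollary}\label{coroStability}
Fix $K$, $M$, $s>s_0$ and an admissible partition. There exists a modulus of continuity $\eta$ such that
$$\norm{\gamma_1-\gamma_2}_{L^2(\Omega)}\leq\eta\left(\norm{\Lambda^\Gamma_{\gamma_1}-\Lambda^\Gamma_{\gamma_2}}\right)$$
for all $\gamma_1,\gamma_2\in\G(K,\Omega)$ with $\norm{\gamma_j}_{H^s(\Omega_i)}\leq M$. In particular, a family of admittivities with $L^2$ integral modulus of continuity $Mt^s$, $s>s_0$, is $L^2$-stable for measurements on any arc.
\end{corollary}

Theorem \ref{theoMain} is a consequence of an interior statement. Write $L_j=-\nabla\cdot\gamma_j\nabla$ and let $G_j:H^{-1}(\Omega)\to H^1_0(\Omega)$ be its inverse. We say that $\gamma_1$ and $\gamma_2$ are \emph{indistinguishable from} an open set $U\subset\Omega$ if $\gamma_1=\gamma_2$ in $U$ and $G_1f=G_2f$ in $U$ for every $f\in H^{-1}$ compactly supported in $U$.

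\begin{theorem}\label{theoInterior}
Let $\Omega$ be any bounded domain, let $O\subset\Omega$ be a subdomain and let $\gamma_1,\gamma_2\in\G(K,\Omega)\cap H^s_{loc}(O)$ with $s>s_0$. If $\gamma_1$ and $\gamma_2$ are indistinguishable from a nonempty open subset of $O$, then they are indistinguishable from $O$.
\end{theorem}

The proof has three steps.

First we prove a Carleman estimate with subexponential loss. We add to a harmonic weight the logarithmic potential of a measure which records the oscillation of $\gamma$. The usual estimate for $\bar\partial$ works wherever the new weight is not too steep. A point where it is steep is surrounded by a circle on which the weight is much larger, by a variant of the classical $\cos\pi\rho$ theorem (see \cite[Chapter 6]{Hayman}). Inside that circle we only use ellipticity. Adapting a Carleman weight to the problem at hand is an idea that goes back to Wolff \cite{Wolff}.

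Secondly, we consider the operator $\T$ which sends $G_1f$ to $G_2f$, and we show that it is local near a boundary point of the region where the coefficients agree. The scheme of continuing a mixed Green function towards the diagonal comes from the recent solution of the smooth anisotropic problem \cite{OpenAI}; see also \cite{LLS,FK}. Here we only get that $\T$ is an operator of infinite order whose symbol grows slowly.

The third step shows that such an operator cannot change the coefficient. At almost every point we define its symbol by means of Complex Geometric Optics Solutions (CGOS) and their $\bar\partial$-equation in the frequency variable, as in \cite{Nachman,BrownUhlmann}. The symbol has a holomorphic and an antiholomorphic component. Conservation of Wronskians says that, when the symbol is large, the same component cannot dominate at both $k$ and $-k$. By connectedness this cannot happen along a whole circle, and the $\cos\pi\rho$ argument then forces the symbol to be bounded.

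We stress two limitations. The constant $s_0$ given by the proof is very close to $1$, and we do not determine the optimal exponent. Moreover, the modulus $\eta$ in Corollary \ref{coroStability} comes from compactness, so it is not explicit as the one in \cite{FP} is. On the other hand, the result is specific to the plane: in higher dimensions uniqueness holds for real conductivities in $W^{1,2}$ and fails in $W^{1,p}$ for every $p<2$, see \cite{CJLT1,CJLT2}.

The three steps occupy Sections \ref{secCarleman}, \ref{secLocality} and \ref{secRigidity}. In Section \ref{secFinal} we cross the interfaces and prove Theorem \ref{theoMain} and Corollary \ref{coroStability}.

\subsection{Notation}

We write $B_r=B(0,r)$, and $\Cauchy$ stands for the Cauchy transform, so $\bar\partial\Cauchy f=f$. Pairings and dot products are bilinear. Thus $L=-\nabla\cdot\gamma\nabla$ and its inverse are symmetric. The Lax-Milgram theorem and the inequalities of Caccioppoli and Meyers hold for $L$. Since we are in the plane, solutions of $Lu=0$ are continuous and
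\begin{equation}\label{eqLocal}
\sup_{B(z,r)}|u|+\norm{\nabla u}_{L^2(B(z,r))}\leq C_Kr^{-1}\norm{u}_{L^2(B(z,2r))}.
\end{equation}
We will often use \eqref{eqLocal} without mention. Given a cut-off function $\chi$, the Wronskian is
$$W_\gamma(u,v)=\int\gamma\,\nabla\chi\cdot(u\nabla v-v\nabla u).$$
It does not change if $\chi$ is modified on a compact subset of an open set where $Lu=Lv=0$.

We may assume $s<1$, and we write $\varepsilon=2-2s$. Throughout, $0<\varepsilon\leq10^{-2}$. The final restriction on $\varepsilon$ appears in \eqref{eqEpsilon}.

\section{A Carleman estimate with adapted weights}\label{secCarleman}

\subsection{Minimum modulus}

\begin{lemma}\label{lemMinimum}
Let $\nu$ be a positive measure in $\C$ of mass at most $n$, with $n\geq2$, and let
$$P(z)=\int\log\left|1-\frac zw\right|d\nu(w),\qquad I(\rho)=\int\log\left(1+\frac\rho{|w|}\right)d\nu(w)<\infty.$$
Given $E\subset(0,\infty)$ of length at most $\rho/(2n)$, there exists $r\in[2\rho,Cn^5\rho]\setminus E$ such that $P(z)\geq I(\rho)-1$ for $|z|=r$.
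\end{lemma}

\begin{proof}
Take $\rho=1$. Let $\sigma(w)=\max\{|w|,1\}$ and
$$a=\int\sigma^{-1/4}d\nu,\qquad b=\int\log^+\frac1{|w|}\,d\nu,\qquad p(r)=\int\log\left|1-\frac r\sigma\right|d\nu.$$
Then $I(1)\leq a+b$, and $P(z)\geq b+p(|z|)$ for $|z|\geq2$. The identity $\int_0^\infty\log|1-r|\,r^{-5/4}dr=4\pi$ gives $\int_0^\infty p(r)r^{-5/4}dr=4\pi a$.

We have $p\leq0$ on $(0,2]$ and $p(r)\leq n\log r$ for $r\geq2$. Hence, for $C$ large, the complement of $S=[2,Cn^5]\setminus E$ contributes at most $1$ to the last integral, and $2\leq\int_Sr^{-5/4}dr\leq4$. If $p<a-1$ on $S$ we would get $4\pi a\leq4a-1$, which is absurd.
\end{proof}

\subsection{The estimate}

Fix a radial mollifier $\phi\geq 0$ supported in $B_1$. Given $T>0$ and a small constant $\eta>0$, write
$$\phi_T=T^2\phi(T\cdot),\qquad u_T=\phi_T*u,\qquad\ell=\frac1{\eta T},\qquad Mu(z)=\Big(\fint_{B(z,\ell)}|\nabla u|^2\Big)^{1/2}.$$
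For any constant $c$ in the set \eqref{eqValues} we have $c\Delta u=\nabla\cdot((c-\gamma)\nabla u)-Lu$. Therefore
\begin{equation}\label{eqLaplacian}
|\Delta u_T(z)|\leq C\eta^{-1}T\Big(\fint_{B(z,1/T)}|\gamma-c|^2\Big)^{1/2}Mu(z)+C|\phi_T*Lu(z)|.
\end{equation}
Applying Caccioppoli's inequality to $u$ minus a constant, splitting $u=u_T+(u-u_T)$ and using Poincar\'e's inequality, we also get
\begin{equation}\label{eqReverse}
Mu(z)^2\leq C\fint_{B(z,4\ell)}\left(|\nabla u_T|^2+\eta^2(Mu)^2\right)+C\ell^{-2}\norm{Lu}^2_{H^{-1}(B(z,2\ell))}.
\end{equation}
In both estimates $C$ depends only on $K$.

\begin{theorem}\label{theoCarleman}
Let $D$ be a disk and $\gamma\in\G(K,3D)\cap H^s(3D)$. For $t$ large enough, the estimate
$$\norm{e^\varphi u}_{H^1}\leq\exp(t^{4\varepsilon})\norm{e^\varphi Lu}_{H^{-1}}$$
holds for every $u\in H^1$ supported in $\overline D$ and every $\varphi$ which is harmonic, with $|\nabla\varphi|\leq t$, in the $1/t$-neighborhood of $\supp u$.
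\end{theorem}

\begin{proof}
Let $T=t^{1+20\varepsilon}$ and $\rho=T^{-1}\log^2t$. For $w\in2D$ set
$$\mathcal E(w)^2=T^2\inf_c\fint_{B(w,2/T)}|\gamma-c|^2,\qquad\mbox{so that}\qquad\int_{2D}\mathcal E^2\leq CT^{\varepsilon}.$$
With a large constant $A$ to be chosen after $\eta$, define
$$\nu(z)=AT^2\int_{2D}e^{-|z-w|/\rho}\left(1+\mathcal E(w)^2\right)dw.$$
This density has mass at most $n:=t^{2\varepsilon}$, it satisfies $1\leq\nu\leq t^C$ in $2D$, and
\begin{equation}\label{eqTempered}
\nu(z)\leq e^{|z-z'|/\rho}\nu(z').
\end{equation}
Our weight is $\Phi=\varphi+\nu*\log|\cdot|$. Note that $|\Phi-\varphi|\leq Cn\log t$ in $2D$ and that
$$|\nabla\Phi|\leq t+J\leq t^C,\qquad\mbox{where }J=\nu*|\cdot|^{-1}.$$
We will prove that $X\leq CS$, where
$$X=\int e^{2\Phi}\nu\,(Mu)^2,\qquad S=\exp(t^{3\varepsilon})\norm{e^\varphi Lu}_{H^{-1}}^2.$$

Recall the inequality
\begin{equation}\label{eqDbar}
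\int e^{2\Phi}\Delta\Phi\,|f|^2\leq2\int e^{2\Phi}|\bar\partial f|^2\qquad\mbox{for compactly supported }f.
\end{equation}
We apply it to $\partial u_T$ and to $\overline{\bar\partial u_T}$. The square of the first term on the right of \eqref{eqLaplacian} is at most $C\eta^{-2}A^{-1}\nu(Mu)^2$. Hence
\begin{equation}\label{eqSmooth}
\int e^{2\Phi}\nu|\nabla u_T|^2\leq C\eta^{-2}A^{-1}X+S.
\end{equation}

Call a point $z$ \emph{steep} if $J(z)>1/\ell$. By \eqref{eqTempered}, which holds for $J$ as well, if $z$ is not steep then $e^{2\Phi}\nu$ is comparable on $B(z,4\ell)$ to its value at $z$, with an absolute constant. Integrating \eqref{eqReverse} and using \eqref{eqSmooth}, the points which are not steep contribute at most
$$C\left(\eta^{-2}A^{-1}+\eta^2\right)X+CS\leq\tfrac12X+CS$$
to $X$, once $\eta$ and $A$ are suitably fixed.

Let $z$ be a steep point with $Mu(z)\neq0$. By \eqref{eqTempered}, $\nu$ is comparable to a constant on $B(z,\rho)$, so
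$$\int\log\left(1+\frac\rho{|w-z|}\right)\nu(w)\,dw\geq c\rho J(z)\geq c\eta\log^2t.$$
Since $Cn^5\rho\leq1/(4t)$, Lemma \ref{lemMinimum} gives a radius $r\in[2\rho,1/(4t)]$ such that
$$\Phi\geq\Phi(z)+c\eta\log^2t-3\qquad\mbox{on the ring }\mathcal R=\{r<|w-z|<r+t^{-C}\}.$$
Caccioppoli's inequality with a cut-off varying only in $\mathcal R$, followed by Poincar\'e's inequality in $\mathcal R$, yields
$$Mu(z)^2\leq t^C\int_{\mathcal R}(Mu)^2+t^C\norm{Lu}^2_{H^{-1}(B(z,2r))}.$$
Thus $e^{2\Phi(z)}\nu(z)Mu(z)^2\leq t^Ce^{-2c\eta\log^2t}X+S$, and the steep points contribute at most $\frac14X+CS$.

We have shown that $X\leq CS$, which bounds $\norm{e^\varphi\nabla u}_{L^2}$. To bound $\norm{e^\varphi u}_{L^2}$, use \eqref{eqDbar} with the weight $\varphi+|z|^2$.
\end{proof}

\subsection{Consequences}\label{secConsequences}

Theorem \ref{theoCarleman} has the usual corollaries, because its loss is subexponential. Assume that $\gamma\in H^s_{loc}(O)$.

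Taking $\varphi=-\tau\log|z-p|$ and optimizing in $\tau$ we obtain the three circles inequality. If $Lu=0$ in a small disk $B(p,r_3)$, $r_1<r_2<r_3$ and $\log(r_2/r_1)/\log(r_3/r_1)<a<1$, then
\begin{equation}\label{eqThree}
\sup_{B(p,r_2)}|u|\leq C\norm{u}_{L^2(B(p,r_1))}^{1-a}\norm{u}_{L^2(B(p,r_3))}^a.
\end{equation}
Chains of disks give H\"older propagation of smallness and unique continuation from open sets.

Runge approximation follows. Let $Z_0$ and $Z$ be disks with disjoint closures in $O$, and let $G$ be the Dirichlet inverse of $L$ in $\Omega$. Every solution in a neighborhood of $\overline Z$ is a limit in $L^2(Z)$ of functions $GF$ with $F\in L^2(Z_0)$. Indeed, if $f\in L^2(Z)$ annihilates these functions, then $Gf$ vanishes in $Z_0$ and hence in $O\setminus\overline Z$, so $f$ annihilates that solution too.

Finally, let $D'\subset D$ be open, and let $\varphi$ be harmonic with $|\nabla\varphi|\leq t$ in its $1/t$-neighborhood. By duality there is a linear operator $G_\varphi$, defined for $f\in H^{-1}$ compactly supported in $D'$, such that
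\begin{equation}\label{eqRightInverse}
LG_\varphi f=f\mbox{ in }D',\qquad\norm{e^{-\varphi}G_\varphi f}_{H^1(D')}\leq\exp(t^{4\varepsilon})\norm{e^{-\varphi}f}_{H^{-1}}.
\end{equation}

\section{Locality of the transfer operator}\label{secLocality}

We begin the proof of Theorem \ref{theoInterior}. Let $Z_0$ be a disk whose closure lies in the given open set, and let $U$ be the component of $O\setminus\supp(\gamma_1-\gamma_2)$ which contains it. By unique continuation, $G_1F=G_2F$ in $U$ for $F\in L^2(Z_0)$. By symmetry, if $f$ is compactly supported in $U$ then $G_1f=G_2f$ in $Z_0$, and hence in $U$. So the coefficients are indistinguishable from $U$, and we must show that $U=O$.

Otherwise there is a disk $B\subset U$ with a boundary point in $O\setminus U$. After shrinking $B$ and applying a similarity, we can assume that
$$B=B(1,1)\subset U,\qquad0\notin U,\qquad\overline{B_3}\subset O\setminus\overline{Z_0}.$$
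We will reach a contradiction by showing that $\gamma_1=\gamma_2$ near the origin.

\subsection{A first transfer}

\begin{lemma}\label{lemFirst}
For every $\rho\in(0,1)$ there exist $\rho'\in(0,\rho/2)$ and $C$ with the following property. For every solution of $L_1u=0$ near $\overline{B_\rho}$ there is a unique solution $\T u$ of the second equation in $B_{\rho'}$ which equals $u$ on $U\cap B_{\rho'}$, and
$$\sup_{B_{\rho'}}|\T u|\leq C\norm{u}_{L^2(B_\rho)}.$$
The same holds with the equations interchanged.
\end{lemma}

\begin{proof}
By Runge approximation and unique continuation it suffices to prove the bound for $u=G_1F$ and $\T u=G_2F$, with $F\in L^2(Z_0)$. Assume that $\norm{u}_{L^2(B_\rho)}=1$.

We argue by duality as in \cite{RulandSalo}. Let $f\in L^2(B_{\rho/2})$. Green's formula and propagation of smallness in $O\setminus\overline{B_{\rho/2}}$ give an exponent $b\in(0,1)$ such that, for all $\tau\geq1$,
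$$\left|\int fu\right|\leq C\norm{G_1f}_{L^2(B_\rho\setminus B_{2\rho/3})}\leq C\tau^{1-b}\norm{G_1f}_{L^2(Z_0)}+C\tau^{-b}\norm{f}_{L^2}.$$
By the Hahn-Banach theorem there is $F_\tau\in L^2(Z_0)$ with
$$\norm{F_\tau}_{L^2}\leq C\tau^{1-b},\qquad\norm{u-G_1F_\tau}_{L^2(B_{\rho/2})}\leq C\tau^{-b}.$$
For $\tau$ large we may take $F_\tau=F$. Taking differences for $\tau=2^j$, we write $F$ as a finite sum of functions $F^j$, $j\geq0$, with $\norm{F^j}_{L^2}\leq C2^{j(1-b)}$ and $\norm{G_1F^j}_{L^2(B_{\rho/2})}\leq C2^{-jb}$.

On the disk $B(\rho/4,\rho/4)\subset U\cap B_{\rho/2}$ we have $G_2F^j=G_1F^j$. Apply \eqref{eqThree} with $p=r_1=\rho/4$ and with $r_2$ so close to $r_1$ that we can take $a<b$. Then $|G_2F^j|\leq C2^{j(a-b)}$ in a fixed neighborhood of $0$, and these bounds are summable.
\end{proof}

Fix $\rho_0=1/20$ and let $\rho_1=\rho_0'$. Write $\mathcal F=\Omega\setminus U$. The next lemma says that the behavior of a solution very close to the origin does not affect the transfer far from it.

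\begin{lemma}\label{lemFar}
There exists $\rho_2\in(0,\rho_1/4)$ such that, for every $f\in H^{-1}$ compactly supported in $U$, the functions $u_j=G_jf$ satisfy
$$\norm{u_2-u_1}_{L^2(\Omega\setminus B_{\rho_1/2})}\leq C\norm{\,|u_1|+|\nabla u_1|\,}_{L^2(\mathcal F\setminus B_{\rho_2})}.$$
\end{lemma}

\begin{proof}
Let $g\in L^2(\Omega\setminus B_{\rho_1/2})$ have norm one and let $v=G_2g$. Then
$$\int g\,(u_2-u_1)=\int(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla v.$$
For $\rho_2$ small, Lemma \ref{lemFirst} gives a solution of $L_1\tilde v=0$ in $B_{3\rho_2}$, bounded in $H^1$, such that $e=v-\tilde v$ vanishes on $U\cap B_{3\rho_2}$. Take $\chi\in C_c^\infty(B_{2\rho_2})$ equal to $1$ on $B_{\rho_2}$. The part $(1-\chi)u_1$ of $u_1$ gives an acceptable term. Since $\int\gamma_1\nabla u_1\cdot\nabla(\chi e)=\langle f,\chi e\rangle=0$, the other part gives
$$\int(\gamma_1-\gamma_2)\nabla(\chi u_1)\cdot\nabla v=\int\gamma_1\nabla(\chi u_1)\cdot\nabla e=W_{\gamma_1}(u_1,e).$$
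The integrand of this Wronskian vanishes outside $\mathcal F\setminus B_{\rho_2}$.
\end{proof}

\subsection{Shrinking the range}

\begin{proposition}\label{propoLocal}
There is a neighborhood $V$ of the origin such that, for $x\in V$, $r$ small and $F\in L^2(Z_0)$,
\begin{equation}\label{eqLocality}
|G_2F(x)|\leq\exp(r^{-20\varepsilon})\sup_{B(x,r)}|G_1F|.
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta(z)=z/(1-z)$. Outside $B$ we have $|\zeta+1|\leq1$, that is, $\real\zeta\leq-|\zeta|^2/2$. Choose $c>0$ such that $\real\zeta\leq-3c$ on $B_{1/4}\setminus(B\cup B_{\rho_2})$, and set
$$D=B_{1/4}\cap\{\real\zeta<c\},\qquad D_\infty=B_{1/4}\cap\{\real\zeta<-2c\}.$$
For $|\zeta(x)|<c/2$, $|\theta|=1$ and $\lambda$ large, consider the harmonic function
$$\varphi(z)=\frac1\lambda\real\left[\theta\left(e^{\lambda(\zeta(z)-\zeta(x))}-1\right)\right].$$
Write $r=e^{-c\lambda}$ and $\varphi_\infty=-\real\theta/\lambda$. Then $|\varphi|+|\nabla\varphi|\leq Cr^{-3}$ in a fixed neighborhood of $\overline D$, and $|\varphi-\varphi_\infty|\leq r$ in $D_\infty$.

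For $t\geq0$, we denote by $Q_t$ any factor of the form $\exp\left(C((1+t)r^{-3})^{4\varepsilon}\right)$. Such factors absorb the loss in Theorem \ref{theoCarleman} for the weights $\pm t\varphi$, as well as powers of $1+t$ and $1/r$.

Fix a small absolute constant $c_1$, then a large $\lambda_0$, and let $\rho_3=c_1/(2\lambda_0)$. We take $V$ to be a small disk centered at $0$ and contained in $B_{\rho_3'}$, and we let $x\in V$ and $\lambda\geq\lambda_0$. By Lemma \ref{lemFirst}, $\T w(x)$ is defined for every solution $w$ in $D$.

\begin{claim}\label{claimWeighted}
If $L_1w=0$ in $D$, then $|\T w(x)|\leq Q_te^{2tr}\norm{e^{-t\varphi}w}_{H^1(D)}$.
\end{claim}

Assume that the last norm is $1$, and write $E=Q_te^{t(\varphi_\infty+r)}$, so that $\norm{w}_{H^1(D_\infty)}\leq E$. Take $\chi_0\in C_c^\infty(D)$ equal to $1$ near $\overline{B_{2\rho_0}}\setminus B$. The support of $\nabla\chi_0$ is covered by $B$ and $D_\infty\setminus\overline{B_{2\rho_0}}$. Accordingly we split $L_1(\chi_0w)=f+f_0$, with $\norm{f_0}_{H^{-1}}\leq E$. Let $u_j=G_jf$ and $w_0=G_1f_0$, so $u_1=\chi_0w-w_0$. Since $w_0$ is a solution in $B_{2\rho_0}$, we can define
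$$e=u_2-u_1+\T w_0-w_0\qquad\mbox{in }B_{\rho_1}.$$
This function vanishes on $U\cap B_{\rho_1}$ and it satisfies $L_2e=\nabla\cdot((\gamma_2-\gamma_1)\nabla w)$. By uniqueness, $\T w=w+e$ in $V$.

Lemmas \ref{lemFirst} and \ref{lemFar} give $\norm{e}_{L^2(B_{\rho_1}\setminus B_{\rho_1/2})}\leq E$. Let $\chi\in C_c^\infty(B_{\rho_1})$ be $1$ near $\overline{B_{\rho_1/2}}$. The commutator $[L_2,\chi]e$ is supported in $\mathcal F\cap B_{\rho_1}\setminus B_{\rho_2}\subset D_\infty$, and its $H^{-1}$ norm is at most $E$ by Caccioppoli's inequality. Theorem \ref{theoCarleman} with the weight $-t\varphi$ yields $\norm{e^{-t\varphi}\chi e}_{H^1}\leq Q_te^{2tr}$. Since $\varphi(x)=0$, the claim follows from \eqref{eqLocal}.

\medskip
By Lemma \ref{lemFirst} there is $\mu_x\in L^2(B_{\rho_3})$ with $\T u(x)=\int u\mu_x$. Let $G$ be the Dirichlet inverse of $L_1$ in $B_{1/4}$ and let $g=G\mu_x$. This is a solution in $\{|z-x|>c_1/\lambda_0\}$ and
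\begin{equation}\label{eqGreen}
\T u(x)=W_{\gamma_1}(u,g)\qquad\mbox{for every solution }u\mbox{ in }D.
\end{equation}
If $g$ can be continued as a solution to the exterior of a smaller disk, the cut-off in \eqref{eqGreen} can be shrunk accordingly. We assume that $g$ has been continued to $\{|z-x|>c_1/\lambda\}$, and we will continue it to $\{|z-x|>10r\}$.

Consider the sector
$$S_\theta=\left\{z:\ 10r<|z-x|<10c_1/\lambda,\ \ |\arg(\theta(z-x))|<\pi/4\right\}.$$
As $\zeta'(0)=1$ and $c_1$ and $V$ are small, $|\varphi(z)|\leq\frac32|z-x|$ in $B(x,10c_1/\lambda)$ and $\varphi(z)\geq\frac12|z-x|$ in $S_\theta$. For $t\in r^3\N$, $t>0$, let $G^t=G_{t\varphi}$ be the right inverse of $L_1$ in $D$ given by \eqref{eqRightInverse}, and let $G^0=G$. If $f\in H^{-1}$ is compactly supported in $S_\theta$, then
\begin{equation}\label{eqDecay}
\norm{e^{-t\varphi}G^tf}_{H^1(D)}\leq Q_te^{-4tr}\norm{f}_{H^{-1}}.
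\end{equation}
The differences $G^tf-G^{t+r^3}f$ are solutions in $D$, and consecutive weights are comparable. By Claim \ref{claimWeighted} the limit
$$\langle g_\theta,f\rangle:=\lim_{t\to\infty}\T(Gf-G^tf)(x)$$
exists, and
$$|\langle g_\theta,f\rangle|\leq\sum_{t}Q_te^{-2tr}\norm{f}_{H^{-1}}\leq\exp(r^{-17\varepsilon})\norm{f}_{H^{-1}}.$$
Thus $g_\theta\in H^1(S_\theta)$, with norm at most $\exp(r^{-17\varepsilon})$.

If $f=L_1\psi$ with $\psi\in C_c^\infty(S_\theta)$, then $Gf=\psi$, so the solution $Gf-G^tf$ itself satisfies a bound like \eqref{eqDecay}. By the claim the limit is zero. Hence $L_1g_\theta=0$ in $S_\theta$.

If $f$ is supported in $S_\theta\cap\{|z-x|>8c_1/\lambda\}$, then $\varphi\geq4c_1/\lambda$ on its support, while $\varphi\leq3c_1/\lambda$ in $B(x,2c_1/\lambda)$. Therefore $G^tf\to0$ in $H^1$ of that disk. Using \eqref{eqGreen} with a cut-off supported there,
$$\langle g_\theta,f\rangle=W_{\gamma_1}(Gf,g)=\langle g,f\rangle.$$
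So $g_\theta=g$ in the outer part of $S_\theta$. By unique continuation the functions $g_\theta$ agree with $g$ and with each other on the overlaps. Six sectors give the desired continuation, and \eqref{eqGreen} yields
$$|\T u(x)|\leq\exp(r^{-18\varepsilon})\sup_{B(x,30r)}|u|.$$
Since $10e^{-c\lambda}\leq c_1/(2\lambda)$, by induction this holds for every $\lambda\geq\lambda_0$, and \eqref{eqLocality} follows.
\end{proof}

\subsection{Conservation of Wronskians}

By Proposition \ref{propoLocal} and Runge approximation, $\T$ extends to a linear map from solutions of $L_1u=0$ in any open subset of $V$ to solutions of $L_2u=0$ in the same set. It commutes with restrictions, it is the identity on subsets of $U$, and
\begin{equation}\label{eqT}
|\T u(x)|\leq\exp(r^{-20\varepsilon})\sup_{B(x,r)}|u|.
\end{equation}
Unique continuation gives $\T1=1$.

\begin{lemma}\label{lemWronskian}
Let $Z$ be a disk with closure in $V$, let $\chi\in C_c^\infty(Z)$ and $u,v\in H^1(Z)$. Assume that $L_1u=0$ in $Z$ and that $\chi=1$ near the support of $L_1v$. Then $W_{\gamma_2}(\T u,\T v)=W_{\gamma_1}(u,v)$.
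\end{lemma}

\begin{proof}
By Runge approximation we can assume that $u$ is a solution in $V$. Both sides vanish if $L_1v=0$, so we can assume that $v=Gf$. For any $f\in H^{-1}$ compactly supported in $V$, the difference
$$W_{\gamma_2}(\T u,\T Gf)-W_{\gamma_1}(u,Gf)$$
does not depend on the cut-off $\chi\in C_c^\infty(V)$, as long as it equals $1$ near $\supp f$. This difference is of the form $\langle g,f\rangle$ with $g\in H^1_{loc}(V)$. It vanishes when $f=L_1\psi$ for a test function $\psi$, because then $Gf=\psi$ vanishes near $\supp\nabla\chi$. It also vanishes when $f$ is supported in $U$, because $\chi$ can then be supported in $U$. So $g$ is a solution which vanishes on $U\cap V$, and $g=0$.
\end{proof}

\section{Rigidity of the transfer operator}\label{secRigidity}

In this section we finish the proof of Theorem \ref{theoInterior} by showing that $\gamma_1=\gamma_2$ almost everywhere in $V$.

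As $s>1/2$, the finiteness of the Gagliardo seminorm implies that almost every $x_0\in V$ satisfies
$$\fint_{B(x_0,\rho)}|\gamma_j-c_j|^2\leq C\rho\quad\mbox{for small }\rho,\qquad\mbox{where }c_j=\gamma_j(x_0).$$
Fix such a point, write $\kappa=c_1/c_2$, and rescale $B(x_0,\rho)$ to $B_1$. Wronskians are invariant under this change. The functions $h_j=(\gamma_j/c_j-1)\mathbf 1_{B_1}$ satisfy $\norm{h_j}_{L^4}\leq C\rho^{1/4}$. We will let $\rho\to0$, and we set
$$N=\rho^{-\beta},\qquad m=N^{1/300},$$
where $\beta\in(0,1)$ is a small absolute constant.

The letter $\delta$ stands for quantities bounded by $CN^{C'}\rho^{1/4}$, with $C'$ absolute. Only finitely many exponents $C'$ occur, and we choose $\beta$ so that always $\delta\leq N^{-10}$. We now fix $s_0$ by requiring that $\varepsilon\leq10^{-2}$ and
\begin{equation}\label{eqEpsilon}
40\,\varepsilon\leq\beta/300.
\end{equation}
Then $(\rho/N)^{-20\varepsilon}\leq m$, and in the new variables \eqref{eqT} gives
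\begin{equation}\label{eqScaled}
|\T u(z)|\leq e^m\sup_{B(z,1/N)}|u|.
\end{equation}
Our goal is to show that $\kappa=1+o(1)$.

\subsection{Almost holomorphic functions}

We need a vector-valued form of the similarity principle.

\begin{lemma}\label{lemSimilarity}
Let $F$ be a $C^1$ function from $B_1$ to a Hilbert space with $\norm{\bar\partial F}\leq\delta\norm F$, $\norm F\leq e^n$ and $\norm{F(0)}\geq e^{-n}$, where $n\geq2$. There is a holomorphic $F_0$ with $\norm{F-F_0}\leq C\delta\norm{F}$, and there is a positive measure $\nu$ of mass at most $Cn$ such that
\begin{equation}\label{eqRiesz}
\log\norm{F_0(z)}=\int\log|z-w|\,d\nu(w)+H(z),\qquad|H|+|\nabla H|\leq Cn\quad\mbox{in }B_{1/4}.
\end{equation}
Given $R\geq n$, call $z\in B_{1/5}$ \emph{$R$-regular} if $\int\log\big(1+\frac1{R|z-w|}\big)d\nu(w)\leq1$. Then:
\begin{enumerate}
\item[(i)] The moduli of the points which are not $R$-regular form a set of length at most $CnR^{-1/2}$.
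\item[(ii)] If $z$ is $R$-regular and $z'\in B_{1/5}$, then $\norm{F(z)}\geq e^{-Cn\log R}$ and
$$\norm{F(z')-F(z)}\leq C\left(\delta+R|z'-z|\right)e^{CR|z'-z|}\norm{F(z)}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bar\partial F=QF$ with $Q(z)$ of rank at most one and $\norm Q\leq\delta$. Solve $S=I+\Cauchy(QS)$ by a Neumann series and take $F_0=S^{-1}F$. Formula \eqref{eqRiesz} is the Riesz decomposition of the subharmonic function $\log\norm{F_0}$.

For (i), use $|z-w|\geq\big||z|-|w|\big|$ and Chebyshev's inequality in the variable $|z|$. At a regular point, \eqref{eqRiesz} gives the lower bound in (ii). By the concavity of the logarithm it also gives $\norm{F_0(z')}\leq Ce^{CR|z'-z|}\norm{F_0(z)}$, and Cauchy's estimates complete the proof.
\end{proof}

\subsection{Complex geometric optics solutions}

For $|k|\leq N$ write $\omega_k(z)=e^{\real kz}$, $\Cauchy_kf=e^{kz}\Cauchy(e^{-kz}f)$ and $\Cauchy_k'f=\overline{\Cauchy_k\bar f}$. Define
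$$\mathcal K_ku=\tfrac12\left(\Cauchy_k(h_1\bar\partial u)+\Cauchy_k'(h_1\partial u)\right),\qquad\mbox{so that}\qquad\Delta\mathcal K_ku=\nabla\cdot(h_1\nabla u).$$
If $u+\mathcal K_ku=u_0$, then $L_1u=-c_1\Delta u_0$ in $B_1$. Moreover, $e=u-u_0$ satisfies
\begin{align*}
\norm{e/\omega_k}_{L^2(B_2)}&\leq C\norm{h_1}_{L^4}\norm{\nabla u/\omega_k}_{L^2(B_1)},\\
\norm{\nabla e/\omega_k}_{L^2(B_1)}&\leq CN\norm{e/\omega_k}_{L^2(B_2)}+C\norm{h_1\nabla u_0/\omega_k}_{L^2},
\end{align*}
by Young's and Caccioppoli's inequalities. Hence $I+\mathcal K_k$ is injective on $H^1(B_2)$. It is invertible for $k=0$ by the Lax-Milgram theorem in the plane, and $\mathcal K_k-\mathcal K_0$ is compact. So it is invertible for $|k|\leq N$, with smooth dependence on $k$. The same two inequalities show that
\begin{equation}\label{eqClose}
|\nabla u_0|\leq N^C\omega_k\quad\mbox{implies}\quad\norm{(u-u_0)/\omega_k}_{H^1(B_1)}\leq\delta.
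\end{equation}

Let $\psi_1(z,k)$ and $\psi_2(z,k)$ be the solutions which correspond to $u_0=e^{kz}$ and $u_0=e^{\bar k\bar z}$. Both equal $1$ when $k=0$. We have $\partial_{\bar k}\Cauchy_k=0$ and $\partial_k\Cauchy_kf=\frac1\pi e^{kz}\int e^{-kw}f(w)\,dw$. Differentiating the integral equation, we get
\begin{equation}\label{eqTransport}
\partial_{\bar k}\psi_1=\tau_1(k)\psi_2,\qquad\partial_k\psi_2=\tau_2(k)\psi_1,\qquad|\tau_1|+|\tau_2|\leq\delta.
\end{equation}
The functions $\Theta_i=\T\psi_i$ satisfy \eqref{eqTransport} too. By \eqref{eqScaled}, $|\Theta_i|\leq e^{2m}\omega_k$ in $B_{9/10}$. We define the \emph{symbol} of $\T$ as
$$\mathbf a(z,k)=e^{-kz}\left(\Theta_1(z,k),\overline{\Theta_2(z,k)}\right)\in\C^2.$$
Then $|\partial_{\bar k}\mathbf a|\leq\delta|\mathbf a|$ and $\mathbf a(z,0)=(1,1)$.

\subsection{Freezing the symbol}

We will use the scales
$$R=m^{200},\qquad d=m^{-201},\qquad\sigma=N/m^{30}=m^{270}.$$
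Let $\mathcal N$ be the set of points of the square lattice of side $\sigma/m$ which satisfy $N/m^{13}\leq|k|\leq2N/m$. It has at most $Cm^{60}$ elements. We use the notation $u_T$ and $Mu$ of Section \ref{secCarleman}, now with $\ell=1/N$ and $T=N/\eta$.

\begin{lemma}\label{lemFreeze}
There is a point $z_0\in B_{1/20}$ with the following property. For every $k\in\mathcal N$ there are numbers $A_{ij}(k)$, $i,j\in\{1,2\}$, such that, writing $\mathsf M=\sum|A_{ij}|+Ne^{-m^2}$, $u=\Theta_i(\cdot,k)$ and $u^0=A_{i1}e^{kz}+A_{i2}e^{\bar k\bar z}$, we have
\begin{equation}\label{eqFreeze}
|u_T-u^0|+|k|^{-1}|\nabla(u_T-u^0)|\leq o(1)\mathsf M\omega_k,\qquad Mu\leq CN\mathsf M\omega_k\qquad\mbox{in }B(z_0,2d),
\end{equation}
and $\norm{(u-u_T)/\omega_k}_{W^{1,4/3}(B(z_0,d))}\leq\delta\mathsf M$.
\end{lemma}

\begin{proof}
We treat both indices at once, writing $u=(\Theta_1,\Theta_2)(\cdot,k)$. For $z\in B_{1/2}$, let $F(z)$ be the pair formed by the constant $e^{-m^2}$ and the function
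$$y\mapsto e^{-N|y|}e^{-k(z+y)}\left(\partial u_T,\overline{\bar\partial u_T}\right)(z+y)\qquad\mbox{in }L^2(B_{1/8}).$$
The logarithm of the weight $e^{-N|y|}/\omega_k(z+y)$ is $2N$-Lipschitz. We integrate \eqref{eqReverse} against the square of this weight and absorb the term with $\eta^2$, taking $\eta$ small. The points at distance $O(1/N)$ from $\partial B_{1/8}$ contribute less than $e^{-m^2}$. Thus
\begin{equation}\label{eqControlM}
\norm{e^{-N|\cdot|}(Mu/\omega_k)(z+\cdot)}_{L^2(B_{1/8})}\leq C\norm{F(z)}.
\end{equation}
By \eqref{eqLaplacian}, $|\Delta u_T|\leq\delta Mu$, so $\norm{\bar\partial F}\leq\delta\norm F$. Lemma \ref{lemSimilarity} applies to $F(\cdot/2)$ with $n=m^2$. Since $m^{60}m^2R^{-1/2}\to0$, there is a point $z_0\in B_{1/20}$ which corresponds to an $R$-regular point for all $k\in\mathcal N$.

Let $\mathsf B=N\norm{F(z_0)}$. By \eqref{eqControlM} and Lemma \ref{lemSimilarity}(ii),
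\begin{equation}\label{eqGrowth}
|\nabla u_T(z)|\leq CMu(z)\leq C\mathsf B\,\omega_k(z)e^{CR|z-z_0|}\qquad\mbox{for }|z-z_0|\leq1/30.
\end{equation}
In $B(z_0,1/R)$ the functions $e^{-kz}\partial u_T$ and $e^{-kz}\overline{\bar\partial u_T}$ are $O(\mathsf B)$, and their $\bar\partial$-derivatives are at most $\delta\mathsf B$. As $Rd\to0$, they are constant up to $o(\mathsf B)$ in $B(z_0,3d)$. These constants define $A_{ij}$ in such a way that $|\nabla(u_T-u^0)|\leq o(\mathsf B)\omega_k$ in $B(z_0,3d)$.

By \eqref{eqGrowth} and the bound $|u|\leq Ce^{2m}\omega_k$, the region $|y|>d$ contributes $o(\norm{F(z_0)})$ to $\norm{F(z_0)}$. Hence $\mathsf B\leq C|k|\mathsf M$.

To estimate $u_T-u^0$ at $z\in B(z_0,2d)$, integrate its gradient along the segment from $z$ to $z-\bar k/(40|k|)$. Along it $\omega_k$ decays at the rate $|k|$, which is much larger than $R$ and $1/d$. By \eqref{eqGrowth} the integral is $o(\mathsf B/|k|)\omega_k(z)$, and the value at the endpoint is $o(\mathsf M)\omega_k(z)$. This proves \eqref{eqFreeze}.

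Finally, $\Delta u=-\nabla\cdot(h_2\nabla u)$. So in each disk of radius $1/N$ the function $u$ is harmonic up to an error whose $W^{1,4/3}$ norm is at most $C\norm{h_2}_{L^4}$ times the $L^2$ norm of $\nabla u$ in that disk. Convolution with $\phi_T$ preserves harmonic functions, and the last assertion follows.
\end{proof}

Translating $z_0$ to the origin multiplies $\psi_1$ and $\psi_2$ by constants and leaves the symbol unchanged, so from now on $z_0=0$. Define
$$\mathbf A(k)=\mathbf a(\cdot,k)\in L^2(B_d;\C^2),\qquad\left(a_1(k),\overline{a_2(k)}\right)=\fint_{B_d}\mathbf a(\cdot,k),$$
where $B_d$ carries its normalized measure. We apply Lemma \ref{lemSimilarity} to $\mathbf A(N\cdot)$ with $n=3m$, and we say that $k$ is \emph{good} if both $k/N$ and $-k/N$ are $m^{30}$-regular. The moduli of the frequencies in $B_{N/5}$ which are not good form a set of length at most $CN/m^{14}$.

\begin{proposition}\label{propoUnitary}
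If $k$ is good and $N/m^{12}\leq|k|\leq N/m$, then
\begin{equation}\label{eqNormA}
|a_1(k)|^2+|a_2(k)|^2=(1+o(1))\norm{\mathbf A(k)}^2>0
\end{equation}
and, for $i\in\{1,2\}$,
\begin{equation}\label{eqUnitary}
a_i(k)a_i(-k)=\kappa+o(1)\left(1+\norm{\mathbf A(k)}\norm{\mathbf A(-k)}\right).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lemSimilarity}(ii), replacing $k$ with a closest point of $\mathcal N$ changes $\mathbf A(\pm k)$ by $o(\norm{\mathbf A(\pm k)})$. So we may assume that $k\in\mathcal N$, that $\mathsf M_\pm:=\norm{\mathbf A(\pm k)}\geq e^{-Cm\log m}$, and that
\begin{equation}\label{eqSlow}
\norm{\mathbf A(k')-\mathbf A(k)}\leq C\left(m^{-1}+|k'-k|/\sigma\right)e^{C|k'-k|/\sigma}\mathsf M_+\qquad\mbox{for }|k'|<N/5,
\end{equation}
together with the analogous estimate at $-k$.

\emph{The symbol is diagonal.} By Lemma \ref{lemFreeze}, up to $o(\mathsf M)$ in norm,
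$$\mathbf A(k)=\left(A_{11}+A_{12}e^{\bar k\bar z-kz},\ \overline{A_{22}}+\overline{A_{21}}e^{\bar k\bar z-kz}\right).$$
Let $k'$ be a neighbor of $k$ in $\mathcal N$. The functions $1$, $e^{\bar k\bar z-kz}$ and $e^{\bar k'\bar z-k'z}$ are asymptotically orthonormal in $B_d$, because $|k|d$, $|k'|d$ and $|k-k'|d$ tend to infinity. In particular $\mathsf M\leq C\mathsf M_+$, both at $k$ and at $k'$. Since $\mathbf A(k')=\mathbf A(k)+o(\mathsf M_+)$, it follows that $A_{12}$ and $A_{21}$ are $o(\mathsf M_+)$ and that $A_{ii}=a_i(k)+o(\mathsf M_+)$. This gives \eqref{eqNormA}. The same holds at $-k$.

\emph{A singular solution.} Let $\Sigma(\cdot,k)$ solve the integral equation with $u_0=\pi\Cauchy_k\phi_N$. By the mean value property $u_0=e^{kz}/z$ for $|z|>1/N$, so $L_1\Sigma$ is supported in $\overline{B_{1/N}}$. As $\partial_ku_0=e^{kz}$, differentiating and using \eqref{eqClose} we get
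$$\partial_k\Sigma=b_1(k)\psi_1,\qquad\partial_{\bar k}\Sigma=b_2(k)\psi_2,\qquad|b_1-1|+|b_2|\leq\delta.$$
Cover the annulus $\{d/4<|z|<d\}$ by finitely many sectors of the form $\{\real(\theta z)\geq|z|/2\}$, with $|\theta|=1$. In one of them, writing $k_t=k-t\theta$,
$$\T\Sigma(z,k)=\T\Sigma(z,k_{N/10})+\int_0^{N/10}\left(\theta b_1\Theta_1+\bar\theta b_2\Theta_2\right)(z,k_t)\,dt.$$
By \eqref{eqScaled} the first term is at most $e^{2m-Nd/80}\omega_k(z)$, which is negligible. In the integral we write $\Theta_i$ in terms of the symbol and use \eqref{eqSlow}. The error made by freezing the symbol at $k$ is controlled by
$$\mathsf M_+\int_0^\infty e^{-td/8}\left(m^{-1}+t/\sigma\right)e^{Ct/\sigma}dt=o(\mathsf M_+/d),$$
because $\sigma d\to\infty$. Since $\int_0^\infty\theta e^{-t\theta z}dt=1/z$, we conclude that
\begin{equation}\label{eqSingular}
\Big(\fint_{d/4<|z|<d}\Big|e^{-kz}\T\Sigma(z,k)-\frac{a_1(k)}z\Big|^2\Big)^{1/2}=o(\mathsf M_+/d).
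\end{equation}

\emph{The Wronskians.} Let $\chi$ be a standard cut-off which equals $1$ on $B_{d/2}$ and is supported in $B_{3d/4}$. Write $u=\Theta_1(\cdot,-k)$ and $v=\T\Sigma(\cdot,k)$. By Lemma \ref{lemFreeze}, \eqref{eqSingular} and \eqref{eqLocal}, near $\supp\nabla\chi$ the functions $u/\omega_{-k}$ and $v/\omega_k$ are bounded in $L^\infty\cap H^1$ by $N^C\mathsf M_-$ and $N^C\mathsf M_+$ respectively. Hence we may replace $\gamma_2$ by $c_2$, integrate by parts and replace $u$ by $u_T$, obtaining
$$c_2^{-1}W_{\gamma_2}(u,v)=-\int v\left(2\nabla\chi\cdot\nabla u_T+u_T\Delta\chi\right)+O(\delta\mathsf M_+\mathsf M_-).$$
For the coefficient $\gamma\equiv1$, the residue theorem gives $W_\gamma(e^{-kz},e^{kz}/z)=-4\pi k$. By \eqref{eqFreeze} and \eqref{eqSingular},
$$c_2^{-1}W_{\gamma_2}(u,v)=-4\pi k\,a_1(k)a_1(-k)+o(|k|\mathsf M_+\mathsf M_-).$$
On the other hand, \eqref{eqClose} yields
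$$c_1^{-1}W_{\gamma_1}\left(\psi_1(\cdot,-k),\Sigma(\cdot,k)\right)=-4\pi k+O(\delta).$$
Now Lemma \ref{lemWronskian} gives \eqref{eqUnitary} for $i=1$. For $i=2$, repeat the argument with $\psi_2$ and $u_0=\pi\Cauchy_k'\phi_N$.
\end{proof}

\subsection{A topological argument}

\begin{proof}[End of the proof of Theorem \ref{theoInterior}]
Consider a circle $|k|=r$ made of good frequencies, with $N/m^{12}\leq r\leq N/m$. By \eqref{eqNormA} the function
$$q(k)=\frac{|a_1(k)|}{(|a_1(k)|^2+|a_2(k)|^2)^{1/2}}$$
is continuous on it, so there is a point with $q(k)=q(-k)$. At that point the vectors $(|a_1(k)|,|a_2(k)|)$ and $(|a_1(-k)|,|a_2(-k)|)$ are parallel. Therefore
$$|a_1(k)a_1(-k)|+|a_2(k)a_2(-k)|=(1+o(1))\norm{\mathbf A(k)}\norm{\mathbf A(-k)}.$$
Comparing with \eqref{eqUnitary}, we obtain
\begin{equation}\label{eqMinimum}
\min_{|k|=r}\norm{\mathbf A(k)}\norm{\mathbf A(-k)}\leq C.
\end{equation}

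Let $\nu$ be the measure in \eqref{eqRiesz} for $\mathbf A$, written in the variable $k$. Its mass is at most $Cm$. Let $P$ and $I$ be associated with $\nu$ as in Lemma \ref{lemMinimum}. Since $\norm{\mathbf A(0)}=\sqrt2$,
$$\log\norm{\mathbf A(k)}=P(k)+O(1)\qquad\mbox{for }|k|\leq N/m.$$
Apply Lemma \ref{lemMinimum} to the sum of $\nu$ and its image under $k\mapsto-k$, at the scale $r_0=N/m^{10}$. As $E$ we take the moduli of the frequencies which are not good; this is allowed because $|E|\leq Cr_0/m^4$. We find a circle of good frequencies, with radius in $[2r_0,Cm^5r_0]$, on which $P(k)+P(-k)\geq2I(r_0)-1$. By \eqref{eqMinimum}, $I(r_0)\leq C$.

Since $P\leq I(r_0)$ in $B_{r_0}$, the function $\mathbf A$ is bounded in that disk. Cauchy's estimates for its holomorphic approximation give
$$\mathbf A(k)=\mathbf A(0)+o(1)=(1,1)+o(1)\qquad\mbox{for }|k|\leq r_0/m.$$
There is a good frequency with $N/m^{12}\leq|k|\leq r_0/m$, and for it \eqref{eqUnitary} reads $1=\kappa+o(1)$. Letting $\rho\to0$ we get $\gamma_1(x_0)=\gamma_2(x_0)$.

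Thus $\gamma_1=\gamma_2$ almost everywhere in $V$, which contradicts $0\notin U$.
\end{proof}

\section{From the interior to the boundary}\label{secFinal}

\subsection{Crossing an interface}

The first part of the next proof is the method of singular solutions of \cite{Isakov,AlessandriniSingular}, applied at Lebesgue points as in \cite{Brown}.

\begin{lemma}\label{lemCross}
Let $\Omega'$ be a bounded domain and $\gamma_1,\gamma_2\in\G(K,\Omega')$. Let $O_1\subset\Omega'$ be a Lipschitz domain with $\gamma_1,\gamma_2\in H^s(O_1)$, $s>s_0$. Let $Q\Subset\Omega'$ be a coordinate rectangle which $\partial O_1$ crosses as a Lipschitz graph, and let $Z=Q\setminus\overline{O_1}$. Assume that the coefficients are indistinguishable from $Z$. Then, after a common modification in $Z$, they are indistinguishable from $O_1\cup Q$. In particular $\gamma_1=\gamma_2$ in $O_1$.
\end{lemma}

\begin{proof}
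Extend $\gamma_1|_{O_1}$ to a function in $H^s_{loc}(\C)$ and compose it with the projection onto the convex set \eqref{eqValues}. Replace both coefficients by this function in $Z$, and denote the new objects with a tilde.

The new coefficients are still indistinguishable from $Z$. Indeed, let $f$ be compactly supported in $Z$. Then $\tilde G_1f=G_1(f+\nabla\cdot H)$ with $H=(\tilde\gamma_1-\gamma_1)\nabla\tilde G_1f\in L^2(Z)$. Approximating $H$ by fields compactly supported in $Z$, we see that $G_2(f+\nabla\cdot H)=\tilde G_1f$ in $Z$. It follows that $G_2(f+\nabla\cdot H)=\tilde G_2f$, as needed. We drop the tildes. Note that
\begin{equation}\label{eqOrthogonal}
\int(\gamma_1-\gamma_2)\nabla G_1f\cdot\nabla G_2f=\langle f,G_2f-G_1f\rangle=0.
\end{equation}

Since $s>1/2$, at almost every $x_0\in Q\cap\partial O_1$ the graph has a tangent, and the traces $c_j$ of $\gamma_j|_{O_1}$ are Lebesgue values of their $H^s$ extensions (see \cite[Chapter 6]{AdamsHedberg}). Blowing up at $x_0$, the coefficient $\gamma_j$ converges in $L^1_{loc}$ to $c_j$ in a half-plane $\Pi$ and to $c_1$ in the opposite one.

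Take a real smooth field $H$ compactly supported in the opposite half-plane, with $\int H\neq0$, and let $v$ be the decaying solution of $-\Delta v=\nabla\cdot H$. Use $f=\nabla\cdot H$ in the rescaled form of \eqref{eqOrthogonal}. By the Lax-Milgram theorem and the density of test functions in $\dot H^1(\C)$, the gradients converge strongly in $L^2(\C)$ to those of the limit problems. By the method of images, the latter equal $2(c_1+c_j)^{-1}\nabla v$ in $\Pi$. Hence $(c_1-c_2)\int_\Pi|\nabla v|^2=0$, that is, $c_1=c_2$.

So $(\gamma_2-\gamma_1)|_{O_1}$ has zero trace on $Q\cap\partial O_1$, and both coefficients belong to $H^s_{loc}(O_1\cup Q)$. Theorem \ref{theoInterior} concludes the proof.
\end{proof}

\subsection{Uniqueness and stability}

\begin{proof}[Proof of Theorem \ref{theoMain}]
Fix a subdomain of the partition and a chain ending at it, which we may assume to have no repetitions. Let $Q$ be a small coordinate rectangle centered on the arc that the first subdomain shares with $\Gamma$, and let $Q'$ be a slightly larger one. Set $\Omega'=\Omega\cup Q'$ and extend both coefficients by $1$.

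The extensions are indistinguishable from $Q'\setminus\overline\Omega$. Indeed, for $f$ compactly supported there, the trace of $G_1f$ on $\partial\Omega$ is supported in $\Gamma$. Replace $G_1f$ inside $\Omega$ by the solution of the second equation with the same trace. Since the local DtN maps agree, the resulting function is $G_2f$.

By Lemma \ref{lemCross}, the coefficients agree in the first subdomain and, after a modification outside it, they are indistinguishable from it. We then apply the same lemma to each consecutive pair in the chain. The modifications only take place in subdomains already visited, so $\gamma_1=\gamma_2$ in the last one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroStability}]
The family is compact in $L^2(\Omega)$. If the corollary failed, there would be two sequences in it converging in $L^2$ to distinct elements $\gamma_1,\gamma_2$ of the family, while the differences of their DtN maps tend to zero. Convergence of the coefficients in $L^2$ implies convergence of $\langle\Lambda^\Gamma_\gamma f,g\rangle$ for fixed $f$ and $g$. Thus $\Lambda_{\gamma_1}^\Gamma=\Lambda_{\gamma_2}^\Gamma$, contradicting Theorem \ref{theoMain}.

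For the last assertion, note that an $L^2$ modulus of continuity $Mt^s$ gives a bound in $H^{s'}$ for every $s'<s$.
\end{proof}

\end{document}
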